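\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\hgt}{ht}

\title[Perfect complexes on intersections of quadrics]
{Perfect complexes on intersections of quadrics: homology of subexponential length}
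\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct perfect complexes over complete intersections of $c$ quadrics
whose total homology is non-zero and has length $\exp(O(\sqrt{c}\log c))$.
Thus the homology of a perfect complex admits no lower bound exponential in
the codimension, whatever the base. The examples exist on the cone over every
smooth complete intersection of quadrics in sufficiently many variables, and
they violate the bound $2^c$ already for $c=3$. We obtain them by mapping a
quantized enveloping algebra to a graded Clifford algebra and applying Koszul
duality to a resolution of Kostant type.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $R$ be a local complete intersection of codimension $c$, and let $F$ be a
bounded complex of finitely generated free $R$-modules. We assume that
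\begin{align*}
h(F) := \sum_i \mathrm{length}\, H^i(F)
\end{align*}
is finite and non-zero, and ask how small it can be. The Koszul complex on
minimal generators of the maximal ideal has $h(F)=2^c$, which suggests the
inequality
\begin{align}\label{intro:bound}
h(F) \ge 2^c.
\end{align}
The group algebra of $(\mathbb{Z}/p)^c$ in characteristic $p$ is a complete
intersection of codimension $c$. For this ring, (\ref{intro:bound}) is the
algebraic form of Carlsson's conjecture on free actions~\cite{Car}, which
VandeBogert~\cite{Van} recently proved for $p=2$. For an arbitrary complete
intersection, the theorem of Avramov--Buchweitz--Iyengar--Miller on Loewy
lengths~\cite{ABIM} gives
\begin{align}\label{intro:linear}
h(F) \ge c+1.
\end{align}

Iyengar and Walker~\cite{IW} found counterexamples to (\ref{intro:bound}) for
$c\ge 8$, in characteristic different from two. They are cones of a Lefschetz
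operator on a Koszul complex. However these complexes, as well as their tensor
products, still have homology of length exponential in $c$. This leaves open
the order of growth between (\ref{intro:linear}) and (\ref{intro:bound}), and
in particular the following weak form of (\ref{intro:bound}).

\begin{ques}\label{intro:question}
Is there a real number $a>1$ such that $h(F)\ge a^c$ for all $R$ and $F$ as
above?
\end{ques}

The purpose of this paper is to show that the answer is no.

\subsection{Complexes with subexponential homology}
Let $k$ be an algebraically closed field of characteristic different from two.
For a system $g=(g_1, \ldots, g_c)$ of quadratic forms in $x_1, \ldots, x_n$,
we set
\begin{align*}
R(g) := k[x_1, \ldots, x_n]/(g_1, \ldots, g_c), \quad
\rank(g) := \min_{0\neq y \in k^c} \rank(y_1g_1+\cdots+y_cg_c).
\end{align*}
Our main result is the following:

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:thm}
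For each $c\ge 1$ there is an integer $\rho(c)=O(c^5\log c)$ with the
following property. If $\rank(g)\ge \rho(c)$, then $R(g)$ is a complete
intersection of codimension $c$, and there is a bounded complex $F$ of
finitely generated graded free $R(g)$-modules such that
\begin{align*}
0<h(F)\le m!.
\end{align*}
Here $m$ is the least positive integer with $m(m-1)/2\ge c$.
\end{thm}

Since $m<\sqrt{2c}+2$, we have $m!=\exp(O(\sqrt{c}\log c))$. Localizing at the
origin, we obtain a negative answer to Question~\ref{intro:question}. The
theorem is also effective in small codimension: it gives $h(F)\le 6$ for
$c=3$, and $h(F)\le 120$ for $c=10$. The hypothesis holds for every smooth
complete intersection of $c$ quadrics in $\mathbb{P}^{n-1}$ with
$n\ge \rho(c)+c-1$ (see Corollary~\ref{cor:smooth}).

The rings in Theorem~\ref{intro:thm} have large Krull dimension. We prove
nothing about Artinian complete intersections, and hence nothing about
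Carlsson's conjecture. We also do not determine whether $m!$ can be replaced
by a polynomial in $c$.

\subsection{Quantum groups and Clifford algebras}
The Koszul dual of $R(g)$ is a graded Clifford algebra $\Cl(g)$, which is
finite over a polynomial ring $S$ in $c$ variables. Under this duality, the
length of homology on one side is bounded by the rank of a free complex on the
other. So we need a free complex over $\Cl(g)$ of small rank with finite
dimensional homology.

A classical source of such complexes over non-commutative rings is Kostant's
theorem~\cite{Kos}. The complex Lie algebra $\mathfrak{n}$ of strictly upper
triangular $m\times m$ matrices has dimension $m(m-1)/2$, while its trivial
module has a free resolution of total rank $m!$. We use a version $\cA$ of the
quantized enveloping algebra of $\mathfrak{n}$, at a root of unity $q$ whose
order $\ell$ is a power of two. It has a resolution of the same size, and the
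$\ell$-th powers of its root vectors $X_{ij}$ are central. The resolution is
transported to $\Cl(g)$ by the following result.

\begin{thm}\emph{(Theorem~\ref{thm:hom})}\label{intro:thm:hom}
In the setting of Theorem~\ref{intro:thm}, there is an algebra homomorphism
\begin{align*}
\phi \colon \cA \to \Cl(g),
\end{align*}
sending the $X_{ij}$ to homogeneous elements of positive degree, such that the
elements $\phi(X_{ij}^{\ell})$ lie in $S$ and have the origin as their only
common zero.
\end{thm}

The map $\phi$ factors through a quantum affine space by a Feigin
homomorphism~\cite{IM, Ber}. We realize each $q$-commutation relation of that
space in its own matrix algebra, formed from Clifford generators. Such a
matrix algebra degenerates along a hyperplane in $\mathrm{Spec}\, S$, but it
is used by only two of the variables. With sufficiently many variables, enough
of them remain invertible at every point other than the origin.

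\subsection{Notation and convention}
Throughout the paper $k$ is algebraically closed of characteristic different
from two, and $\otimes$ means $\otimes_k$. Modules are left modules. For a
complex $C$ of vector spaces we write $h(C)=\sum_i \dim_k H^i(C)$. The rank of
a complex of free modules is the sum of the ranks of its terms. We denote by
$U_m$ the group of upper unitriangular $m\times m$ matrices, and by $u_i(t)$
the matrix obtained from the identity by placing $t$ in position $(i, i+1)$.

\section{Preliminaries on Koszul duality}
This section recalls the part of the Koszul duality for intersections of
quadrics that we need. The duality is due to
Buchweitz--Eisenbud--Herzog~\cite{BEH} and Kapranov~\cite{Kap}.

\subsection{Graded Clifford algebras}
Let $V$ be a vector space with basis $\xi_1, \ldots, \xi_n$ and dual basis
$x_1, \ldots, x_n$, and let $g=(g_1, \ldots, g_c)$ be quadratic forms on $V$.
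We set $S=k[\chi_1, \ldots, \chi_c]$ with $\deg \chi_j=2$, and view $g$ as the
quadratic map
\begin{align*}
g \colon V \to S_2, \quad g(v)=\sum_j g_j(v)\chi_j.
\end{align*}
We write $g(v, v')$ for the symmetric bilinear map with $g(v, v)=g(v)$, and
similarly for $g_j$. The vectors $v, v'$ are called \textit{orthogonal} if
$g(v, v')=0$.

The \textit{graded Clifford algebra} $\Cl(g)$ is the $S$-algebra generated by
$V$, placed in degree one, with relations $v^2=g(v)$ for $v\in V$. Orthogonal
vectors anticommute in it. As for any Clifford algebra, there is an
isomorphism of graded $S$-modules
\begin{align}\label{chevalley}
\Cl(g) \cong S\otimes \textstyle\bigwedge V,
\end{align}
under which left multiplication by $v$ is the sum of exterior multiplication
by $v$ and contraction with $g(v, -)$.

\subsection{The Koszul duality functor}
Suppose that $g$ is a regular sequence, and set $R=R(g)$. To a graded
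$\Cl(g)$-module $M$ we associate the complex of graded free $R$-modules
\begin{align*}
\Phi(M) := \left(\cdots \to R(i)\otimes M_i \xrightarrow{\ \delta\ }
R(i+1)\otimes M_{i+1} \to \cdots\right), \quad
\delta=\sum_a x_a\otimes \xi_a.
\end{align*}
Indeed $\delta^2=\sum_j g_j\otimes \chi_j=0$. We extend $\Phi$ to bounded
complexes by totalization. Since $\Phi$ is exact, the extension preserves
quasi-isomorphisms.

\begin{lem}\label{lem:tate}
We have $h(\Phi(\Cl(g)))=1$.
\end{lem}
\begin{proof}
By Tate~\cite[Theorem~4]{Tate}, a free resolution of $k$ over $R$ is obtained
by adjoining to $R$ exterior variables $e_1, \ldots, e_n$ of homological
degree one and divided power variables $y_1, \ldots, y_c$ of homological
degree two, with
\begin{align*}
de_a=x_a, \quad dy_j=\sum_{a, b}g_j(\xi_a, \xi_b)x_ae_b.
\end{align*}
Its $R$-dual is $R\otimes S\otimes \bigwedge V$, and by (\ref{chevalley}) the
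dual differential is $\delta$. So $\Phi(\Cl(g))$ computes
$\Ext_R^{\ast}(k, R)$, which is one dimensional as $R$ is Gorenstein.
\end{proof}

\begin{prop}\label{prop:koszul}
Let $P$ be a bounded complex of finitely generated graded free
$\Cl(g)$-modules with $0<h(P)<\infty$. Then there is a bounded complex $F$ of
finitely generated graded free $R$-modules with
\begin{align*}
0<h(F)\le \rank P.
\end{align*}
\end{prop}
\begin{proof}
For $b\gg 0$, the subcomplex $P_{>b}$ of elements of internal degree greater
than $b$ is acyclic. Then $\overline{P}=P/P_{>b}$ is finite dimensional and
quasi-isomorphic to $P$. So $F=\Phi(\overline{P})$ is a bounded complex of
finitely generated graded free $R$-modules, quasi-isomorphic to $\Phi(P)$.
Filtering $P$ by its terms and using Lemma~\ref{lem:tate}, we obtain
$h(F)\le \rank P$.

The differential $\delta$ vanishes on $F\otimes_R k$, so
$h(F\otimes_R k)=h(\overline{P})\neq 0$. A bounded acyclic complex of free
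modules is contractible, hence $F$ is not acyclic.
\end{proof}

\section{Quantum unitriangular matrices}\label{sec:quantum}
Here we introduce the algebra $\cA$ and bound the size of the resolution of
its trivial module. The results are versions of known facts on Feigin
homomorphisms~\cite{IM, Ber}, quantum matrices and their $\ell$-th
powers~\cite{Man, PW, DK}, and the quantum Kostant theorem~\cite{Mal, UGA}.
We give proofs, since we need roots of unity of even order and allow positive
characteristic.

We fix $m\ge 2$ and a root of unity $q\in k$ of order $\ell>m^3/3$. In
particular $q\neq \pm 1$.

\subsection{Quantum affine spaces associated with words}
Let $\epsilon_1, \ldots, \epsilon_m$ be the standard basis of $\mathbb{Z}^m$.
We define a bilinear form by
\begin{align*}
\langle \epsilon_i, \epsilon_j\rangle=
\begin{cases} 1, & i\le j, \\ 0, & i>j. \end{cases}
\end{align*}
Let $\Gamma$ be the lattice spanned by $\alpha_i=\epsilon_i-\epsilon_{i+1}$
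for $1\le i<m$, and let $\hgt \colon \Gamma \to \mathbb{Z}$ be the
homomorphism with $\hgt(\alpha_i)=1$. Note that
$\langle \alpha_i, \alpha_i\rangle=1$ and
$\langle \alpha_{i+1}, \alpha_i\rangle=-1$, while all other
$\langle \alpha_i, \alpha_j\rangle$ vanish.

For a word $w=(i_1, \ldots, i_J)$ in the letters $1, \ldots, m-1$, let $B_w$
be the algebra with generators $t_1, \ldots, t_J$ and relations
\begin{align}\label{rel:t}
t_at_b=q^{\langle \alpha_{i_a}, \alpha_{i_b}\rangle}t_bt_a, \quad a<b.
\end{align}
It is $\Gamma$-graded, with $t_a$ of weight $\alpha_{i_a}$. We set
\begin{align*}
T^w := u_{i_1}(t_1)\cdots u_{i_J}(t_J)\in \Mat_m(B_w).
\end{align*}
This matrix is unitriangular, and $T^w_{ij}$ has weight
$\epsilon_i-\epsilon_j$. The same product in commuting variables defines a
morphism
\begin{align*}
\tau_w \colon \mathbb{A}^J \to U_m.
\end{align*}

\begin{lem}\label{lem:relations}
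The matrix $X=T^w$ satisfies the relations
\begin{align}
X_{is}X_{rj}&=X_{rj}X_{is}, && i\le r, \ j\le s, \label{rel:1} \\
q^{-\langle \epsilon_r, \epsilon_j\rangle}X_{ij}X_{rs}-X_{rs}X_{ij}
&=(q^{-1}-1)X_{is}X_{rj}, && i<r, \ j<s. \label{rel:2}
\end{align}
\end{lem}
\begin{proof}
Let $\bT=\bT^w$ be the $m^2\times m^2$ matrix
\begin{align*}
\bT_{ir, js}=q^{\langle \epsilon_s-\epsilon_r, \epsilon_j\rangle}
T^w_{ij}T^w_{rs}.
\end{align*}
For a non-zero entry, the scalar factor is $q^{-1}$ if $r\le j<s$, and is $1$
otherwise. If $w$ is a concatenation $w'w''$, then $T^w=T^{w'}T^{w''}$, and
(\ref{rel:t}) gives
\begin{align*}
T^w_{ij}T^w_{rs}=\sum_{a, b}
q^{\langle \epsilon_b-\epsilon_r, \epsilon_a-\epsilon_j\rangle}
T^{w'}_{ia}T^{w'}_{rb}T^{w''}_{aj}T^{w''}_{bs}.
\end{align*}
It follows that $\bT^w=\bT^{w'}\bT^{w''}$, because
\begin{align*}
\langle \epsilon_s-\epsilon_r, \epsilon_j\rangle
+\langle \epsilon_b-\epsilon_r, \epsilon_a-\epsilon_j\rangle
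=\langle \epsilon_b-\epsilon_r, \epsilon_a\rangle
+\langle \epsilon_s-\epsilon_b, \epsilon_j\rangle.
\end{align*}

Let $e_{ir}$ be the standard basis of row vectors, and consider the subspaces
\begin{align*}
L^-=\mathrm{Span}\{e_{ir}-e_{ri} : i<r\}, \quad
L^+=\mathrm{Span}\{e_{ii}\}+\mathrm{Span}\{e_{ir}+qe_{ri} : i<r\}.
\end{align*}
We claim that $L^{\pm}\bT\subset B_w\otimes L^{\pm}$. By multiplicativity, we
may assume that $w$ is a single letter $p$. Then $\bT=1+t_1D_1+t_1^2D_2$,
where for $r\neq p$
\begin{gather*}
e_{pr}D_1=e_{p+1, r}, \quad e_{rp}D_1=e_{r, p+1}, \\
e_{pp}D_1=e_{p+1, p}+q^{-1}e_{p, p+1}, \quad e_{pp}D_2=e_{p+1, p+1},
\end{gather*}
and the remaining basis vectors are sent to zero. Both $D_1$ and $D_2$
preserve $L^{\pm}$, so the claim holds.

Applying the claim to $e_{ii}$ and to $e_{ir}-e_{ri}$, we get
$\bT_{ii, sj}=q\bT_{ii, js}$ for $j<s$, and $\bT_{ir, jj}=\bT_{ri, jj}$. These
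are the cases $i=r$ and $j=s$ of (\ref{rel:1}). For $i<r$ and $j<s$, the claim
also gives
\begin{align*}
\bT_{ir, js}-\bT_{ri, js}+\bT_{ir, sj}-\bT_{ri, sj}&=0, \\
\bT_{ir, sj}+q\bT_{ri, sj}&=q(\bT_{ir, js}+q\bT_{ri, js}).
\end{align*}
Since $q\neq -1$, these imply
\begin{align*}
\bT_{ir, sj}=q\bT_{ri, js}, \quad
\bT_{ir, js}-\bT_{ri, sj}=(q^{-1}-1)\bT_{ir, sj},
\end{align*}
which are (\ref{rel:1}) and (\ref{rel:2}) respectively.
\end{proof}

The elements $t_a^{\ell}$ are central in $B_w$, so they can be substituted
into $\tau_w$.

\begin{lem}\label{lem:frobenius}
We have $(T^w_{ij})^{\ell}=\tau_w(t_1^{\ell}, \ldots, t_J^{\ell})_{ij}$.
\end{lem}
\begin{proof}
We use induction on $J$, the case of the empty word being clear. Write
$w=w'p$ for a letter $p$. The only entries in which $T^w$ differs from
$T^{w'}$ are
\begin{align*}
T^w_{i, p+1}=x+y, \quad x=T^{w'}_{i, p+1}, \quad y=T^{w'}_{ip}t_J,
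\quad i\le p.
\end{align*}
By (\ref{rel:1}), $x$ commutes with $T^{w'}_{ip}$. Since
$\langle \epsilon_i-\epsilon_{p+1}, \alpha_p\rangle=1$, we have $xy=qyx$. The
$q$-binomial theorem then gives $(x+y)^{\ell}=x^{\ell}+y^{\ell}$. Since
$\langle \epsilon_i-\epsilon_p, \alpha_p\rangle=0$, we also have
$y^{\ell}=(T^{w'}_{ip})^{\ell}t_J^{\ell}$. This completes the induction.
\end{proof}

\subsection{The algebra $\cA$}

\begin{defi}\label{def:A}
We define $\cA$ to be the algebra with generators $X_{ij}$ for
$1\le i<j\le m$ and relations (\ref{rel:1}), (\ref{rel:2}). Here $X_{ii}=1$,
and $X_{ij}=0$ for $i>j$.
\end{defi}

The algebra $\cA$ is $\Gamma$-graded, with $X_{ij}$ of weight
$\epsilon_i-\epsilon_j$. By the case $r=j$ of (\ref{rel:2}), it is generated
by the elements $E_i=X_{i, i+1}$. Lemma~\ref{lem:relations} gives the
\textit{Feigin homomorphism}
\begin{align*}
\pi_w \colon \cA \to B_w, \quad X_{ij}\mapsto T^w_{ij}.
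\end{align*}
Let $w_0$ be the concatenation of the runs $(m-1, m-2, \ldots, p)$ for
$p=1, \ldots, m-1$. Its length is
\begin{align*}
d := m(m-1)/2=\dim U_m.
\end{align*}

\begin{lem}\label{lem:pbw}
The map $\pi_{w_0}$ is injective, the morphism $\tau_{w_0}$ is dominant, and
each $X_{ij}^{\ell}$ is central in $\cA$. Moreover $\cA$ has an algebra
filtration by $\Gamma$-graded subspaces such that $\mathrm{gr}\, \cA$ is a
skew polynomial ring in the $d$ variables $X_{ij}$.
\end{lem}
\begin{proof}
We filter $\cA$ by giving $X_{ij}$ the degree $\omega(j-i)$, where
$\omega(x)=x(2m-x)$. The right hand side of (\ref{rel:2}) vanishes unless
$i<r\le j<s$. In that case, strict concavity gives
\begin{align*}
\omega(s-i)+\omega(j-r)<\omega(j-i)+\omega(s-r).
\end{align*}
So any two generators of $\mathrm{gr}\, \cA$ commute up to a power of $q$.
Hence $\mathrm{gr}\, \cA$ is a quotient of a skew polynomial ring, and the
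ordered monomials in the $X_{ij}$ span $\cA$.

Write $t_{p, i}\in B_{w_0}$ for the variable of the letter $i$ in the $p$-th
run, so that $1\le p\le i<m$. As the runs are decreasing, we have
\begin{align*}
T^{w_0}_{ij}=\sum t_{p_i, i}\, t_{p_{i+1}, i+1}\cdots t_{p_{j-1}, j-1},
\end{align*}
where the sum is over $1\le p_i<\cdots<p_{j-1}$ with $p_r\le r$ for all $r$.
If $t_{p, i}$ is given degree $p$, this sum has the unique lowest term
\begin{align*}
t_{1, i}\, t_{2, i+1}\cdots t_{j-i, j-1}.
\end{align*}
For a fixed $i$, these terms are the initial products of one sequence of
variables, and different $i$ give disjoint sequences. So their exponent
vectors are linearly independent. Thus the ordered monomials in the
$T^{w_0}_{ij}$ have lowest terms with distinct exponents, and are linearly
independent. It follows that $\pi_{w_0}$ is injective. Comparing the
dimensions of weight spaces, we see that $\mathrm{gr}\, \cA$ is the whole skew
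polynomial ring.

The same argument in commuting variables shows that $\tau_{w_0}$ is dominant.
Finally $\pi_{w_0}(X_{ij}^{\ell})$ is central by Lemma~\ref{lem:frobenius}, so
$X_{ij}^{\ell}$ is central.
\end{proof}

\subsection{Tensor products and duals}
Let $\cM$ be the category of finite dimensional $\Gamma$-graded $\cA$-modules,
and let $k_{\beta}\in \cM$ be the one dimensional module of weight $\beta$. We
recall the rigid monoidal structure on $\cM$.

By Lemma~\ref{lem:pbw}, the two halves of the word $w_0w_0$ give two
embeddings $x\mapsto x'$ and $x\mapsto x''$ of $\cA$ into $B_{w_0w_0}$. Their
images generate the twisted tensor product of two copies of $\cA$, in which
\begin{align*}
x'y''=q^{\langle \beta, \gamma\rangle}y''x'
\end{align*}
for $x, y$ of weights $\beta, \gamma$. The map $\pi_{w_0w_0}$ takes values in
this subalgebra, and sends $E_i$ to $E_i'+E_i''$.

Let $H=\cA\rtimes \Gamma$, where $\beta\in \Gamma$ is written as $K_{\beta}$
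and acts on the weight $\gamma$ part of $\cA$ by
$q^{\langle \beta, \gamma\rangle}$. The twisted tensor product maps to
$H\otimes H$ by $x'\mapsto x\otimes K_{\beta}$ and $y''\mapsto 1\otimes y$.
Hence $H$ is a bialgebra with
\begin{align*}
\Delta(E_i)=E_i\otimes K_{\alpha_i}+1\otimes E_i, \quad
\Delta(K_{\beta})=K_{\beta}\otimes K_{\beta}.
\end{align*}
It is non-negatively graded by height, and its degree zero part is a group
algebra. Such a bialgebra has a bijective antipode $\sigma$
(see~\cite[Section~5.2]{Mon}). The formula for $\Delta$ gives
\begin{align}\label{antipode}
\sigma(E_i)=-E_iK_{\alpha_i}^{-1}, \quad
\sigma^{-1}(E_i)=-K_{\alpha_i}^{-1}E_i=q^{-1}\sigma(E_i).
\end{align}

An object $M\in \cM$ is an $H$-module, with $K_{\beta}$ acting on $M_{\gamma}$
by $q^{\langle \beta, \gamma\rangle}$. So $\cM$ is a monoidal category with
unit $k_0$. The dual vector space of $M$ has two module structures $M^{\vee}$
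and ${}^{\vee}M$, defined by $\sigma$ and $\sigma^{-1}$ respectively. The
evaluation maps
\begin{align*}
M^{\vee}\otimes M \to k_0, \quad M\otimes {}^{\vee}M \to k_0
\end{align*}
are morphisms in $\cM$.

\subsection{The resolution of the trivial module}
The following lemma plays the role of the Casimir operator in Kostant's
theorem.

\begin{lem}\label{lem:casimir}
If $\Tor^{\cA}_j(k, k)$ has a non-zero component of weight $\mu$, then
\begin{align*}
q^{\langle \mu, \mu\rangle-\hgt(\mu)}=\pm 1.
\end{align*}
\end{lem}
\begin{proof}
We may assume $j\ge 1$. The component in question is dual to
$\Ext^j(k_0, k_{\mu})$, taken in the category of graded $\cA$-modules. A
non-zero class in this group is represented by an exact sequence in $\cM$
\begin{align*}
\cE \colon \quad 0\to k_{\mu}\to M_1\to \cdots \to M_j\to k_0\to 0.
\end{align*}
To obtain one, we push out the minimal free resolution of $k_0$ and divide by
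the components of height greater than $\hgt(\mu)$. Each of the four sequences
\begin{align*}
\cE^{\vee}, \quad {}^{\vee}\cE, \quad k_{-\mu}\otimes \cE, \quad
\cE\otimes k_{-\mu}
\end{align*}
defines a class in $\Ext^j(k_{-\mu}, k_0)$. The third class is non-zero,
because $k_{-\mu}\otimes(-)$ only shifts the grading.

We first show that
\begin{align}\label{dual:classes}
[\cE^{\vee}]=\pm[k_{-\mu}\otimes \cE], \quad
[{}^{\vee}\cE]=\pm[\cE\otimes k_{-\mu}].
\end{align}
Let $C$ be the complex $M_1\to \cdots \to M_j\to k_0$ with $k_0$ in degree
zero, and set $L=k_{\mu}[j]$. We have the inclusion $\iota \colon k_0\to C$
and a quasi-isomorphism $\kappa \colon L\to C$. Up to signs, $[\cE]$ is the
morphism $\kappa^{-1}\iota$ in the derived category, and $[\cE^{\vee}]$ is
$\iota^{\vee}(\kappa^{\vee})^{-1}$. We have the identities of chain maps
\begin{align*}
\iota^{\vee}=\ev_C\circ(\id\otimes \iota), \quad
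\ev_C\circ(\id\otimes \kappa)=\ev_L\circ(\kappa^{\vee}\otimes \id).
\end{align*}
They give
$\iota^{\vee}(\kappa^{\vee})^{-1}
=\ev_L\circ(\id_{L^{\vee}}\otimes \kappa^{-1}\iota)$,
which is the first identity in (\ref{dual:classes}). The second is proved in
the same way, with the tensor factors in the opposite order.

Next let $\cF$ be any sequence representing a class in
$\Ext^j(k_{-\mu}, k_0)$, and let $\zeta \colon \Gamma \to k^{\times}$ be a
character. Let $\cF^{\zeta}$ be obtained from $\cF$ by multiplying the action
of each $E_i$ by $\zeta(\alpha_i)$. Multiplication by $\zeta(\beta)$ in weight
$\beta$ is an isomorphism $\cF\to \cF^{\zeta}$, equal to $1$ on $k_0$ and to
$\zeta(\mu)^{-1}$ on $k_{-\mu}$. Hence $[\cF^{\zeta}]=\zeta(\mu)[\cF]$.

By the formula for $\Delta$, we have
$\cE\otimes k_{-\mu}=(k_{-\mu}\otimes \cE)^{\zeta}$ for
$\zeta(\beta)=q^{-\langle \beta, \mu\rangle}$. By (\ref{antipode}), we have
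${}^{\vee}\cE=(\cE^{\vee})^{\zeta}$ for $\zeta(\beta)=q^{-\hgt(\beta)}$.
Therefore
\begin{align*}
[\cE\otimes k_{-\mu}]=q^{-\langle \mu, \mu\rangle}[k_{-\mu}\otimes \cE],
\quad [{}^{\vee}\cE]=q^{-\hgt(\mu)}[\cE^{\vee}].
\end{align*}
Comparison with (\ref{dual:classes}) proves the lemma.
\end{proof}

\begin{prop}\label{prop:kostant}
The minimal graded free resolution of $k$ over $\cA$ has rank at most $m!$.
\end{prop}
\begin{proof}
For a set $\Psi$ of pairs $(i, j)$ with $1\le i<j\le m$, we set
$\mu_{\Psi}=\sum_{(i, j)\in \Psi}(\epsilon_i-\epsilon_j)$. The Koszul
resolution of $k$ over the skew polynomial ring $\mathrm{gr}\, \cA$ has one
generator of weight $\mu_{\Psi}$ for each $\Psi$. Each weight component of the
reduced bar complex of $\cA$ is finite dimensional, and its associated graded
is the corresponding complex for $\mathrm{gr}\, \cA$. So we have
\begin{align}\label{tor:bound}
\sum_j \dim \Tor_j^{\cA}(k, k)_{\mu}\le \#\{\Psi : \mu_{\Psi}=\mu\}.
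\end{align}

We regard $\Psi$ as a tournament on $\{1, \ldots, m\}$: for $i<j$, the player
$i$ beats $j$ if and only if $(i, j)\notin \Psi$. The vector of numbers of
wins is $s=\varrho-\mu_{\Psi}$, where $\varrho=(m-1, \ldots, 1, 0)$. In terms
of the standard inner product, we have $2\langle \mu, \mu\rangle=(\mu, \mu)$
and $\hgt(\mu)=(\mu, \varrho)$ for $\mu\in \Gamma$. As
$\sum_i s_i=\sum_i \varrho_i$, it follows that
\begin{align*}
\hgt(\mu_{\Psi})-\langle \mu_{\Psi}, \mu_{\Psi}\rangle
=\frac{(\varrho, \varrho)-(s, s)}{2}
=\binom{m}{3}-\sum_i\binom{s_i}{2}.
\end{align*}
The last sum counts the triples in which one player beats the other two. So
the right hand side is the number $z$ of cyclic triples (a formula
of~\cite{KB}).

If $\mu_{\Psi}$ occurs in $\Tor^{\cA}(k, k)$, then $\ell$ divides $2z$ by
Lemma~\ref{lem:casimir}. Since $0\le 2z\le 2\binom{m}{3}<\ell$, we get $z=0$.
A tournament without cyclic triples is a total order, and there are $m!$ of
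these. The proposition now follows from (\ref{tor:bound}).
\end{proof}

\begin{exam}\label{exam:heisenberg}
For $m=3$, the element $X_{13}$ is central and
$E_1E_2-qE_2E_1=(1-q)X_{13}$. Two of the eight tournaments are cyclic, and
both have weight $\alpha_1+\alpha_2$. The other six give a resolution
\begin{align*}
0\to \cA\to \cA^{\oplus 2}\to \cA^{\oplus 2}\to \cA\to k\to 0.
\end{align*}
\end{exam}

\section{Homomorphisms to graded Clifford algebras}
We now prove Theorem~\ref{intro:thm:hom}. We first map the quantum affine
space $B_w$ to $\Cl(g)$, leaving some parameters free. We then choose the word
and the parameters so as to control the central elements $X_{ij}^{\ell}$.

\subsection{Systems of quadrics of large rank}
The next lemma is an elementary case of the universality of polynomials of
high rank (cf.~\cite{KZ}).

\begin{lem}\label{lem:vectors}
Let $N\ge 1$ and suppose that $\rank(g)\ge 2cN$. Then $g$ is a regular
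sequence. Moreover for any non-zero $\lambda_1, \ldots, \lambda_N\in S_2$,
there are pairwise orthogonal vectors $v_1, \ldots, v_N\in V$ with
$g(v_a)=\lambda_a$.
\end{lem}
\begin{proof}
We first treat $N=1$. The locus in $V$ where $dg_1, \ldots, dg_c$ are linearly
dependent is the union of the kernels of the forms $\sum_j y_jg_j$ for
$[y]\in \mathbb{P}^{c-1}$. It has codimension at least $2c-(c-1)>c$. Outside
this locus, the zero set $Z$ of $g$ is smooth of codimension $c$. So $Z$ has
codimension $c$, and $g$ is a regular sequence. After a change of basis of
$S_2$, we may assume $\lambda_1=\chi_1$. The zero set of $g_2, \ldots, g_c$
has codimension at most $c-1$, so it contains a vector outside $Z$. A scalar
multiple of this vector is the required $v_1$.

In general, suppose that $v_1, \ldots, v_{a-1}$ have been chosen. The vectors
orthogonal to all of them form a subspace of codimension at most $c(N-1)$. The
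restriction of $g$ to this subspace has rank at least $2cN-2c(N-1)=2c$, so the
first case gives $v_a$.
\end{proof}

\subsection{Realization of quantum affine spaces}
From now on, the order of $q$ is a power of two,
\begin{align*}
\ell=2^{\nu}>m^3/3.
\end{align*}

\begin{lem}\label{lem:block}
Let $v_1, \ldots, v_{2\nu+1}$ be pairwise orthogonal vectors with
$g(v_a)=\lambda$ for all $a$. Then there is a $k$-linear map
$\theta \colon \Mat_{\ell}(k)\to \Cl(g)_{2\nu}$ such that
\begin{align*}
\theta(1)=\lambda^{\nu}, \quad \theta(A)\theta(A')=\lambda^{\nu}\theta(AA').
\end{align*}
Its values are $S$-linear combinations of products of an even number of the
$v_a$.
\end{lem}
\begin{proof}
Consider the Clifford algebra over $k$ with anticommuting generators
$\gamma_1, \ldots, \gamma_{2\nu+1}$ of square one. Its even part is isomorphic
to $\Mat_{2^{\nu}}(k)$, and has as a basis the ordered products $\gamma_I$
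with $\lvert I\rvert$ even. We set
\begin{align*}
\theta(\gamma_I)=\lambda^{\nu-\lvert I\rvert/2}v_I.
\end{align*}
If $I''$ is the symmetric difference of $I$ and $I'$, then
$\gamma_I\gamma_{I'}=\pm \gamma_{I''}$ and
$v_Iv_{I'}=\pm \lambda^{\lvert I\cap I'\rvert}v_{I''}$, with the same sign.
This gives the product formula.
\end{proof}

Let $w=(i_1, \ldots, i_J)$ be a word of length $J\ge 2$. For each pair
$1\le a<b\le J$, we take a non-zero linear form
$\lambda_{ab}=\lambda_{ba}\in S_2$, and set
\begin{align}\label{def:Lambda}
\Lambda_a := \prod_{b\neq a}\lambda_{ab}^{\nu \ell}\in S.
\end{align}

\begin{prop}\label{prop:affine}
Suppose that $\rank(g)\ge (2\nu+1)cJ^2$. Then for any
$f=(f_1, \ldots, f_J)\in k^J$, there is an algebra homomorphism
$\psi \colon B_w\to \Cl(g)$ such that $\psi(t_a)$ is homogeneous of degree
$2\nu(J-1)$ and
\begin{align*}
\psi(t_a)^{\ell}=f_a\Lambda_a.
\end{align*}
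\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:vectors} with $N=(2\nu+1)\binom{J}{2}$. It gives
pairwise orthogonal vectors, divided into blocks of size $2\nu+1$ indexed by
the pairs $a<b$, such that $g$ takes the value $\lambda_{ab}$ on each vector
of the corresponding block. Let $\theta_{ab}$ be the map which
Lemma~\ref{lem:block} attaches to this block. Vectors in different blocks
anticommute, so the images of different $\theta_{ab}$ commute.

Let $Z, Y\in \Mat_{\ell}(k)$ be the matrix
$\mathrm{diag}(1, q, \ldots, q^{\ell-1})$ and the cyclic shift, so that
$ZY=qYZ$ and $Z^{\ell}=Y^{\ell}=1$. We choose $\ell$-th roots of the $f_a$ and
set
\begin{align*}
\psi(t_a)=f_a^{1/\ell}\prod_{b>a}\theta_{ab}(Z)
\prod_{b<a}\theta_{ba}\bigl(Y^{\langle \alpha_{i_b}, \alpha_{i_a}\rangle}\bigr).
\end{align*}
For $a<b$, the only block occurring in both $\psi(t_a)$ and $\psi(t_b)$ is the
one indexed by $(a, b)$. It contributes $\theta_{ab}(Z)$ to the former and
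$\theta_{ab}(Y^{\langle \alpha_{i_a}, \alpha_{i_b}\rangle})$ to the latter. So
the relations (\ref{rel:t}) hold. Finally if $A^{\ell}=1$, then
$\theta_{ab}(A)^{\ell}=\lambda_{ab}^{\nu \ell}$, which gives the formula for
$\psi(t_a)^{\ell}$.
\end{proof}

\subsection{Choice of the parameters}
Suppose that $d=m(m-1)/2\ge c$. We take $w$ to be the concatenation of $3c$
copies of $w_0$, so that $J=3cd$. We choose the linear forms $\lambda_{ab}$
for $a<b$ so that any $c$ of them are linearly independent, and define
$\Lambda_a$ by (\ref{def:Lambda}).

\begin{lem}\label{lem:generic}
There exists $f\in k^J$ such that
\begin{align*}
\tau_w(f_1\Lambda_1(y), \ldots, f_J\Lambda_J(y))\neq 1
\end{align*}
for every non-zero $y\in k^c$.
\end{lem}
\begin{proof}
The $\Lambda_a$ are homogeneous of the same degree, so each entry of the above
matrix is homogeneous in $y$. Hence the pairs $(f, [y])$ for which the matrix
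is the identity form a closed subset
\begin{align*}
W\subset \mathbb{A}^J\times \mathbb{P}^{c-1}.
\end{align*}
It suffices to show that each fiber $W_y\subset \mathbb{A}^J$ has codimension
at least $c$. Indeed this gives $\dim W\le J-1$, so that $W$ does not surject
onto $\mathbb{A}^J$.

We fix $y\neq 0$. At most $c-1$ of the $\lambda_{ab}$ vanish at $y$, so at
most $2(c-1)$ of the $\Lambda_a$ do. We cut the vector $(f_a\Lambda_a(y))_a$
into consecutive pieces $z_1, \ldots, z_{3c}\in \mathbb{A}^d$. Then $W_y$ is
given by
\begin{align}\label{fiber:eq}
\tau_{w_0}(z_1)\cdots \tau_{w_0}(z_{3c})=1.
\end{align}
There is a set $I$ of $c$ indices $p$ such that no $\Lambda_a(y)$ occurring in
$z_p$ vanishes. For $p\in I$, we use $z_p$ as coordinates on $\mathbb{A}^J$ in
place of the corresponding $f_a$.

By Lemma~\ref{lem:pbw}, the morphism $\tau_{w_0}$ is dominant between
varieties of dimension $d$. So its restriction to some dense open subset
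$\Omega\subset \mathbb{A}^d$ has finite fibers. The locus in $\mathbb{A}^J$
where $z_p\notin \Omega$ for all $p\in I$ has codimension at least $c$. On the
part of $W_y$ where $z_p\in \Omega$ for a given $p\in I$, the equation
(\ref{fiber:eq}) determines $z_p$ from the other coordinates up to finitely
many choices. This part has codimension at least $d\ge c$ in $\mathbb{A}^J$.
Therefore $W_y$ has codimension at least $c$.
\end{proof}

Combining the above results, we obtain the following:

\begin{thm}\label{thm:hom}
Suppose that $d=m(m-1)/2\ge c$ and $\ell=2^{\nu}>m^3/3$, and that
\begin{align}\label{rank:condition}
\rank(g)\ge 9(2\nu+1)c^3d^2.
\end{align}
Then there are an integer $D>0$ and an algebra homomorphism
$\phi \colon \cA\to \Cl(g)$ sending weight $\mu$ to degree $D\hgt(\mu)$, such
that the elements $\phi(X_{ij}^{\ell})$ for $i<j$ lie in $S$ and have the
origin as their only common zero.
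\end{thm}
\begin{proof}
We take $f$ as in Lemma~\ref{lem:generic}. The condition
(\ref{rank:condition}) is the hypothesis of Proposition~\ref{prop:affine} for
$J=3cd$, so we can set
\begin{align*}
\phi=\psi\circ \pi_w, \quad D=2\nu(J-1).
\end{align*}
By Lemma~\ref{lem:frobenius}, we have
\begin{align*}
\phi(X_{ij}^{\ell})=\tau_w(f_1\Lambda_1, \ldots, f_J\Lambda_J)_{ij}\in S.
\end{align*}
These forms have positive degree, and by the choice of $f$ they have no common
zero other than the origin.
\end{proof}

\section{Perfect complexes with small homology}
In this last section, we apply Koszul duality to the resolution of
Proposition~\ref{prop:kostant} and deduce Theorem~\ref{intro:thm}.

\subsection{Construction of the complexes}
For $c\ge 1$, let $m$ be the least positive integer with $d=m(m-1)/2\ge c$,
and let $\nu$ be the least integer with $2^{\nu}>m^3/3$. We set
\begin{align*}
\rho(c) := 9(2\nu+1)c^3d^2.
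\end{align*}
We have $m<\sqrt{2c}+2$ and $d\le 2c$, so $\rho(c)=O(c^5\log c)$.

\begin{thm}\label{thm:main}
If $\rank(g)\ge \rho(c)$, then $g$ is a regular sequence, and there is a
bounded complex $F$ of finitely generated graded free $R(g)$-modules with
$0<h(F)\le m!$.
\end{thm}
\begin{proof}
The first statement is part of Lemma~\ref{lem:vectors}. By the assumption on
$k$, there is a root of unity $q\in k$ of order $\ell=2^{\nu}$. Let $G$ be the
minimal graded free resolution of $k$ over $\cA$, and let $\phi$ be the
homomorphism of Theorem~\ref{thm:hom}. We set
\begin{align*}
P := \Cl(g)\otimes_{\cA}G.
\end{align*}
By Proposition~\ref{prop:kostant}, this is a bounded complex of graded free
$\Cl(g)$-modules of rank at most $m!$.

For $i<j$, the element $X_{ij}^{\ell}$ is central in $\cA$ by
Lemma~\ref{lem:pbw}, and it annihilates $k$. So multiplication by it is
null-homotopic on $G$. It follows that $\phi(X_{ij}^{\ell})\in S$ annihilates
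$H^{\ast}(P)$. These elements generate an ideal of finite colength in $S$, and
$H^{\ast}(P)$ is finitely generated over $S$. Therefore $h(P)<\infty$.

Since $\phi$ sends the generators of $\cA$ to elements of positive degree, the
module $H^0(P)=\Cl(g)\otimes_{\cA}k$ surjects onto $k$. So $h(P)>0$, and the
theorem follows from Proposition~\ref{prop:koszul}.
\end{proof}

\subsection{Smooth intersections of quadrics}

\begin{cor}\label{cor:smooth}
Let $X\subset \mathbb{P}^{n-1}$ be a smooth complete intersection of $c$
quadrics with $n\ge \rho(c)+c-1$, and let $R$ be the local ring at the vertex
of the cone over $X$. Then there is a bounded complex $F$ of finitely
generated free $R$-modules with
\begin{align*}
0<h(F)\le m!=\exp(O(\sqrt{c}\log c)).
\end{align*}
In particular, the answer to Question~\ref{intro:question} is negative.
\end{cor}
\begin{proof}
Let $g$ define $X$. We claim that $\rank(g)\ge n-c+1$. Otherwise, after a
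change of basis, the kernel of $g_1$ has dimension at least $c$. Then
$g_2, \ldots, g_c$ have a non-trivial common zero in this kernel, and it gives
a singular point of $X$. This proves the claim.

So Theorem~\ref{thm:main} applies. The homology of the resulting complex is
graded and finite dimensional, hence is unchanged by localization at the
vertex. The ring $R$ has codimension $c$, and $(m!)^{1/c}\to 1$ as
$c\to \infty$. Since a general system of $c$ quadrics defines a smooth
complete intersection, the last statement follows.
\end{proof}

\begin{rmk}\label{rmk:euler}
Let $g$ be a regular sequence, and let $F$ be a bounded complex of finitely
generated graded free $R(g)$-modules with $0<h(F)<\infty$. The Hilbert series
of $R(g)$ is $(1-t^2)^c/(1-t)^n$, so the alternating sum of the Hilbert series
of the $H^i(F)$ is a Laurent polynomial divisible by $(1+t)^c$. Thus $2^c$
divides the Euler characteristic of $F$. In particular, our complexes have
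Euler characteristic zero whenever $m!<2^c$, so they are not resolutions of
modules.

It also follows that $h(F)$ is even. Together with (\ref{intro:linear}), this
proves (\ref{intro:bound}) for such complexes when $c\le 2$. So the complex
with $h(F)\le 6$ for $c=3$, which comes from Example~\ref{exam:heisenberg},
violates (\ref{intro:bound}) in the least codimension possible in this
setting.
\end{rmk}

\end{document}
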